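\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\cH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The volumetric Minkowski inequality for varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minkowski inequality, first variation, optimal transport.}
\subjclass[2020]{49Q20; 52A40; 49Q22}

\begin{abstract}
We consider varifolds of codimension one in $\R^{n+1}$, $n\geq2$, which enclose a given volume. We prove that the round sphere is the unique minimiser of the total first variation. In particular the sharp volumetric Minkowski inequality holds for all sets of finite perimeter, with the mean curvature understood as a measure. No convexity, regularity or lower density bound is assumed.
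\end{abstract}

\maketitle

\section{Introduction}

Let $E\subset\R^{n+1}$, $n\geq2$, be a smooth convex body, and let $H$ be the sum of the principal curvatures of $\partial E$. Write $B$ for the unit ball, $\omega_n=(n+1)|B|$ for the area of $\Sn$, and $P(E)$ for the perimeter. Minkowski's inequality and the isoperimetric inequality give
\begin{equation}\label{classical}
 \frac1{n\omega_n}\int_{\partial E}H\,d\cH^n
 \geq\Big(\frac{P(E)}{\omega_n}\Big)^{\frac{n-1}n}
 \geq\Big(\frac{|E|}{|B|}\Big)^{\frac{n-1}{n+1}}.
\end{equation}
The comparison of the first and last terms is the \emph{volumetric Minkowski inequality}. We are concerned with its validity for singular boundaries, where the total mean curvature is replaced by the total first variation of area. We begin by recalling this notion.

A varifold $V$ will mean a finite Radon measure on the set of pairs $(x,S)$, where $x\in\R^{n+1}$ and $S$ is an $n$-dimensional linear subspace, identified with the orthogonal projection onto it. Its total first variation is
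\[
 \|\delta V\|=\sup\Big\{\int S:DX(x)\,dV(x,S):\ X\in C^1_c(\R^{n+1};\R^{n+1}),\ |X|\leq1\Big\},
\]
where $M:N=\tr(M^TN)$. A function $u\in BV(\R^{n+1})$ with $Du=\nu|Du|$ determines a varifold $V_u$, the image of $|Du|$ under $x\mapsto(x,\nu(x)^\perp)$. For $u=\mathbf 1_E$ this is the reduced boundary $\partial^*E$ with multiplicity one, denoted by $V_E$. If $E$ is bounded and smooth, then $\|\delta V_E\|=\int_{\partial E}|H|\,d\cH^n$.

Our main theorem reads as follows.

\begin{thm}\label{main}
Let $n\geq2$, let $u\in BV(\R^{n+1})$ be non-zero, and let $V$ be a varifold with $V\geq V_u$. Then
\begin{equation}\label{main-ineq}
 \|\delta V\|\geq n\omega_n\Big(\frac1{|B|}\int_{\R^{n+1}}|u|^{\frac{n+1}{n-1}}\,dx\Big)^{\frac{n-1}{n+1}}.
\end{equation}
Equality holds with both sides finite if and only if $u$ is a multiple of the characteristic function of a ball and $V=V_u$. In particular, every set $E$ of finite perimeter with $0<|E|<\infty$ satisfies
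\begin{equation}\label{sets}
 \|\delta V_E\|\geq n\omega_n\Big(\frac{|E|}{|B|}\Big)^{\frac{n-1}{n+1}},
\end{equation}
with equality only for balls, up to null sets.
\end{thm}

\begin{rem}
For a convex polyhedron $E\subset\R^3$ with edge lengths $\ell_e$ and exterior dihedral angles $\alpha_e$, the inequality \eqref{sets} says that
\[
 \Big(\sum_e\ell_e\sin\frac{\alpha_e}2\Big)^3>48\pi^2|E|.
\]
The classical inequality has $\alpha_e/2$ in place of $\sin(\alpha_e/2)$. To our knowledge Theorem \ref{main} is new even in this case.
\end{rem}

The problem of extending \eqref{classical} beyond convex bodies was raised by Trudinger \cite{Tru}, Huisken, and Chang and Wang \cite{CW}. The first inequality in \eqref{classical} was proved for star-shaped mean convex domains by Guan and Li \cite{GL}, and for outward minimising domains by Huisken (see \cite{FS}), using the inverse mean curvature flow. Chang and Wang \cite{CW} and Qiu \cite{Qiu} obtained the volumetric inequality by optimal transport when the boundary has positive mean and scalar curvatures. Agostiniani, Fogagnolo and Mazzieri \cite{AFM} then proved that every bounded smooth domain $E$ satisfies
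\begin{equation}\label{hull}
 \frac1{n\omega_n}\int_{\partial E}|H|\,d\cH^n\geq\Big(\frac{P(E^*)}{\omega_n}\Big)^{\frac{n-1}n},
\end{equation}
where $E^*\supset E$ is the strictly outward minimising hull. They deduced \eqref{sets} for such domains, and this is the closest earlier result to ours. For $n=2$ the hull has recently been removed from \eqref{hull} by Li and Li \cite{LL} and by Fogagnolo and Mazzieri \cite{FM}. The corresponding question for smooth domains with $n\geq3$ is stated as open in \cite{FM}, and we do not answer it here.

Less is known in the presence of singularities. The inequalities of Allard \cite{All} and of Michael and Simon \cite{MiS} imply \eqref{sets} with a smaller constant, and Menne and Scharrer \cite{MeS} have given a version of these inequalities for diffuse varifolds. Brendle's sharp form \cite{Bre} of the Michael--Simon inequality was extended to integral varifolds by Santilli \cite{San} and Tsiamis \cite{Tsi}. Its extremal is the flat disc, however, so it yields \eqref{sets} only up to a factor, which is $1/2$ in $\R^3$.

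Nor can the sharp constant be reached by approximating $\|\delta V_E\|$ with smooth domains. The unit cube $Q\subset\R^3$ has $\|\delta V_Q\|=12\sqrt2$. If bounded smooth domains $E_j$ converge to $Q$ in $L^1$, then $\liminf P(E_j^*)\geq\liminf P(E_j^*\cap Q)\geq6$, and \eqref{hull} gives
\[
 \liminf_{j\to\infty}\int_{\partial E_j}|H|\,d\cH^2\geq\sqrt{96\pi}>12\sqrt2 .
\]
The same numbers show that the first inequality in \eqref{classical} is false for the first variation. A proof of \eqref{sets} therefore cannot follow the chain \eqref{classical} through the perimeter.

Our argument transports the measure $|u|^{\frac{n+1}{n-1}}dx$ optimally to the uniform measure on the unit \emph{sphere}. The potential $\psi$ is a convex function with unit gradient, and the fibres of $\nabla\psi$ are half-lines, almost all carrying the same mass. We insert $\nabla\psi$ in the first variation. The arithmetic--geometric mean inequality bounds the integrand in terms of the Gauss curvature of the level sets of $\psi$ and the angle at which the rays cross the boundary. When $n\geq2$ the dependence on this angle is absorbed by the coarea factor, and what remains is a weighted Sobolev inequality on each ray.

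Testing a first variation or a positive tensor with the gradient of a transport potential is an idea used by Castillon \cite{Cas}, Serre \cite{Ser} and Brendle and Eichmair \cite{BE}, as well as in \cite{CW,Qiu}. Transport onto a hypersurface was studied by Gangbo and McCann \cite{GM}. The volume estimate along rays is in the spirit of Heintze and Karcher \cite{HK} and of the needle decompositions of Klartag \cite{Kla}.

The inequality is proved in \S\ref{sec:lower} and the equality case in \S\ref{sec:equal}. In \S\ref{sec:conv} we show that almost minimisers of \eqref{sets} converge to a ball. The proof of the inequality applies to stress tensors which do not come from varifolds, and in \S\ref{sec:gen} we discuss two such generalisations.

\section{Preliminaries}

In this section we fix notation and collect some facts on stress tensors and convex functions. Throughout, $q=\frac{n+1}{n-1}$ and $\sigma$ is the area measure on $\Sn$. A subscript $\ep$ denotes convolution with a non-negative, radial, compactly supported mollifier $\eta_\ep$. For functions of bounded variation and sets of finite perimeter we refer to \cite{AFP,Mag}.

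\subsection{Stress tensors}
A \emph{stress} is a finite Radon measure $T$ on $\R^{n+1}$ with values in the positive semidefinite symmetric matrices. We put
\[
 \|\dv T\|=\sup\Big\{\int DX:dT:\ X\in C^1_c(\R^{n+1};\R^{n+1}),\ |X|\leq1\Big\}.
\]
The stress of a varifold is $T_V(U)=\int_{\{x\in U\}}S\,dV(x,S)$, and $\|\dv T_V\|=\|\delta V\|$.

\begin{lem}\label{test}
If $\phi$ is smooth and convex with $|\nabla\phi|\leq1$, then $\int D^2\phi:dT\leq\|\dv T\|$.
\end{lem}
\begin{proof}
Take $X=\chi(x/R)\nabla\phi$, where $0\le\chi\le1$ is a cut-off function equal to one near the origin. The term containing $\nabla\chi$ is $O(1/R)$ since $T$ is finite. The other term has a non-negative integrand, so Fatou's lemma applies as $R\to\infty$.
\end{proof}

For $z\in\Sn$ and a positive semidefinite matrix $M$, let $M_z$ be the restriction of the quadratic form $M$ to $z^\perp$, and define
\[
 d_z(M)=(\det M_z)^{1/n}.
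\]
The function $d_z$ is monotone, concave and homogeneous of degree one, hence superadditive. It defines a measure $d_z(T)=d_z(dT/d\tau)\,\tau$, where $\tau=\tr T$. We say that $T$ \emph{encloses} $u\in BV(\R^{n+1})$ if
\begin{equation}\label{enclose}
 d_z(T)\geq|z\cdot Du|\quad\text{as measures, for every }z\in\Sn.
\end{equation}
By Jensen's inequality, \eqref{enclose} implies
\begin{equation}\label{enclose-ep}
 d_z(T_\ep(x))\geq(\eta_\ep*d_z(T))(x)\geq|z\cdot\nabla u_\ep(x)|\quad\text{for all $x$ and $z$.}
\end{equation}

\begin{lem}\label{var-enc}
If $n\geq2$ and $V\geq V_u$, then $T_V$ encloses $u$.
\end{lem}
\begin{proof}
We have $T_V\geq(I-\nu\otimes\nu)|Du|$. If $\nu'$ is the projection of $\nu$ to $z^\perp$, then $\det(I-\nu\otimes\nu)_z=1-|\nu'|^2=(z\cdot\nu)^2$. Hence $d_z(I-\nu\otimes\nu)=|z\cdot\nu|^{2/n}\geq|z\cdot\nu|$.
\end{proof}

For $s\neq0$ let $E_s=\{u/s>1\}$. These sets have finite volume, and almost all of them have finite perimeter. The coarea formula \cite[Theorem 3.40]{AFP} holds for both $Du$ and $|Du|$. So the normal to $\partial^*E_s$ is $\pm\nu$ almost everywhere for almost every $s$, and
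\begin{equation}\label{levels}
 V_u=\int_\R V_{E_s}\,ds,\qquad |z\cdot Du|=\int_\R|z\cdot D\mathbf 1_{E_s}|\,ds.
\end{equation}

\subsection{Convex functions with unit gradient}
We call a convex $1$-Lipschitz function $\psi:\R^{n+1}\to\R$ a \emph{unit potential} if its subdifferential $\partial\psi(x)$ contains a unit vector at every point. Let $G$ be the Borel set of points $x$ at which there is an expansion
\begin{equation}\label{taylor}
 \psi(x+y)=\psi(x)+\xi(x)\cdot y+\tfrac12A(x)y\cdot y+o(|y|^2)
\end{equation}
with $A(x)$ symmetric. By Alexandrov's theorem \cite[Theorem 14.25]{Vil}, $G$ has full measure, and \eqref{taylor} holds at a point if and only if
\begin{equation}\label{subgrad}
 z'=\xi(x)+A(x)y+o(|y|)\quad\text{uniformly for }z'\in\partial\psi(x+y).
\end{equation}
Moreover $A\geq0$, and the distributional Hessian satisfies $D^2\psi\geq A\,dx$. On $G$ we have $|\xi|=1$. Taking unit vectors $z'$ in \eqref{subgrad} shows that $A\xi=0$.

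It also follows from \eqref{subgrad} that $G$ is a countable union of Borel sets on which $\xi$ is Lipschitz. We may therefore apply the area and coarea formulae \cite[3.2.20, 3.2.22]{Fed} to $\xi$, on $G$ or on its intersection with a rectifiable set. In each case the differential is the restriction of $A$ to the tangent space.

\subsection{Transport to the sphere}
We use the Brenier--McCann theorem \cite{McC}: if two finite measures on $\R^{n+1}$ have equal mass and the first is absolutely continuous, then the gradient of some convex function, with values in $(-\infty,\infty]$, pushes the first forward to the second.

\begin{lem}\label{potential}
If $f\geq0$ and $\int f\,dx=|B|$, then there is a unit potential for which $\xi$ pushes $f\,dx$ forward to $\sigma/(n+1)$.
\end{lem}
\begin{proof}
Let $\psi_0$ be given by the Brenier--McCann theorem. The set $Y$ of points where $\psi_0$ is differentiable with $|\nabla\psi_0|=1$ carries $f\,dx$. Define
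\[
 \psi(x)=\sup_{y\in Y}\big(\psi_0(y)+\nabla\psi_0(y)\cdot(x-y)\big).
\]
Then $\psi\leq\psi_0$, with equality on $Y$, so $\psi$ is finite, convex and $1$-Lipschitz. Any limit point of the slopes along a maximising sequence at $x$ is a unit subgradient at $x$. Finally $\nabla\psi_0(y)\in\partial\psi(y)$ for $y\in Y$, so $\xi=\nabla\psi_0$ on $Y\cap G$.
\end{proof}

\section{Decomposition into rays}

Let $f$ and $\psi$ be as in Lemma \ref{potential}. We need no regularity theory for $\psi$, because second order differentiability propagates along rays.

\begin{lem}\label{propagate}
Let $x\in G$, $z=\xi(x)$ and $t>0$. Then $x+tz\in G$, and
\[
 \xi(x+tz)=z,\qquad A(x+tz)=A(x)\big(I+tA(x)\big)^{-1}.
\]
\end{lem}
\begin{proof}
Write $A=A(x)$. For small $y$ put $y'=(I+tA)^{-1}y$ and $v=y-y'=tAy'$. Since $\psi$ is $1$-Lipschitz,
\begin{align*}
 \psi(x+tz+y)&\leq\psi(x+y')+|tz+v|\\
 &\leq\psi(x+y')+t+z\cdot v+\tfrac t2|Ay'|^2.
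\end{align*}
For the reverse inequality choose a unit vector $z'\in\partial\psi(x+y')$. Then $z'\cdot z=1-\frac12|z'-z|^2$, and $z'-z=Ay'+o(|y|)$ by \eqref{subgrad}. Hence
\begin{align*}
 \psi(x+tz+y)&\geq\psi(x+y')+z'\cdot(tz+v)\\
 &=\psi(x+y')+t-\tfrac t2|z'-z|^2+z\cdot v+(z'-z)\cdot v\\
 &=\psi(x+y')+t+z\cdot v+\tfrac t2|Ay'|^2+o(|y|^2).
\end{align*}
Expanding $\psi(x+y')$ by \eqref{taylor} in both bounds gives
\[
 \psi(x+tz+y)=\psi(x)+t+z\cdot y+\tfrac12Ay'\cdot y+o(|y|^2),
\]
which is the assertion.
\end{proof}

Let $G_+\subset G$ be the set where $A$ has rank $n$. Define
\[
 \rho=\frac1{d_\xi(A)}\quad\text{on }G_+,\qquad L_z=\{x\in G_+:\xi(x)=z\}.
\]

\begin{prop}\label{rays}
\textup{(i)} Each non-empty $L_z$ is, apart possibly from its endpoint, a half-line $\{c(z)+tz:t>0\}$. There is a symmetric operator $R(z)\geq0$ on $z^\perp$ such that along $L_z$
\begin{equation}\label{rho}
 A_z=(R(z)+tI)^{-1},\qquad\rho=\det(R(z)+tI)^{1/n}.
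\end{equation}

\textup{(ii)} For every Borel function $g\geq0$,
\begin{equation}\label{disint}
 \int_{G_+}g\,dx=\int_{\Sn}\int_{L_z}g\rho^n\,d\cH^1\,d\sigma(z).
\end{equation}

\textup{(iii)} We have $f=0$ almost everywhere outside $G_+$, and
\begin{equation}\label{mass}
 \int_{L_z}f\rho^n\,d\cH^1=\frac1{n+1}\quad\text{for almost every }z.
\end{equation}
\end{prop}
\begin{proof}
(i). If $x,x'\in L_z$, then $\psi$ is affine on the segment joining them. So $A(x)(x'-x)=0$, and $x'-x$ is parallel to $z$. By Lemma \ref{propagate}, $L_z$ contains $x+tz$ for all $t>0$, and $A_z^{-1}$ increases by $tI$ from $x$ to $x+tz$. Since $A_z^{-1}$ is positive, $L_z$ is not a whole line, and \eqref{rho} follows.

(ii). The $n$-dimensional Jacobian of $\xi:G_+\to\Sn$ is $\det A_\xi=\rho^{-n}$, so \eqref{disint} is the coarea formula.

(iii). Let $G_0=G\setminus G_+$. By Lemma \ref{propagate}, the ray from a point $x\in G_0$ in the direction $\xi(x)$ stays in $G_0$, and $\xi$ is constant on it. This ray meets one of the countably many hyperplanes $\Pi=\{x_i=k\}$, $k\in\mathbb Z$. Thus $\xi(G_0)$ is the union of the sets $\xi(G_0\cap\Pi)$. Each of these is $\sigma$-null by the area formula, since $A$ has rank less than $n$ on $G_0$. As $\xi$ pushes $f\,dx$ to $\sigma/(n+1)$, we obtain $\int_{G_0}f\,dx=0$. Now \eqref{disint} gives, for every Borel set $Z\subset\Sn$,
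\[
 \frac{\sigma(Z)}{n+1}=\int_{G_+\cap\,\xi^{-1}(Z)}f\,dx=\int_Z\int_{L_z}f\rho^n\,d\cH^1\,d\sigma(z),
\]
which proves \eqref{mass}.
\end{proof}

\section{Lower bound of the first variation}\label{sec:lower}

We start with the inequality on a single ray.

\begin{lem}\label{oneD}
Let $R\geq0$ be a symmetric $n\times n$ matrix and $\rho(t)=\det(R+tI)^{1/n}$. If $w\in BV_{\rm loc}(0,\infty)$ and $\int_0^\infty|w|^q\rho^n\,dt=\frac1{n+1}$, then
\[
 \int_{(0,\infty)}\rho^{n-1}\,d|Dw|\geq1.
\]
If equality holds, then $R=0$ and $w=h\mathbf 1_{(0,r)}$, where $|h|r^{n-1}=1$.
\end{lem}
\begin{proof}
The arithmetic--geometric mean inequality gives $\rho'=\frac\rho n\tr(R+tI)^{-1}\geq1$. Therefore
\begin{equation}\label{vol}
 (n+1)\int_0^s\rho^n\,dt\leq\rho(s)^{n+1}-\rho(0)^{n+1}\leq\rho(s)^{n+1}.
\end{equation}
We may assume that $\int\rho^{n-1}d|Dw|<\infty$. Then $w$ has a limit at infinity, which must be zero. So for almost every $t$,
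\[
 |w(t)|\leq\int\mathbf 1_{(0,s)}(t)\,d|Dw|(s).
\]
Let $\|\cdot\|$ be the norm of $L^q((n+1)\rho^ndt)$. The triangle inequality and \eqref{vol} give
\[
 1=\|w\|\leq\int\|\mathbf 1_{(0,s)}\|\,d|Dw|(s)\leq\int\rho^{n-1}\,d|Dw|.
\]

Suppose that equality holds. The norm is strictly convex and no two of the functions $\mathbf 1_{(0,s)}$ are proportional, so $|Dw|$ is concentrated at one point $r>0$. Thus $w=h\mathbf 1_{(0,r)}$. Equality in \eqref{vol} at $s=r$ forces $\rho(0)=0$ and $\rho'=1$ on $(0,r)$. Hence $\det(R+tI)=t^n$, so $R=0$ and $|h|r^{n-1}=1$.
\end{proof}

In view of Lemma \ref{var-enc}, the next theorem contains \eqref{main-ineq}.

\begin{thm}\label{tensor}
Let $n\geq2$. If a stress $T$ encloses $u\in BV(\R^{n+1})$, then
\[
 \|\dv T\|\geq n\omega_n\Big(\frac1{|B|}\int|u|^q\,dx\Big)^{1/q}.
\]
\end{thm}
\begin{proof}
By \eqref{levels}, $T$ also encloses the truncations $\max\{-k,\min\{u,k\}\}$, and these belong to $L^q$. By monotone convergence we may therefore assume that $u\in L^q$. We may also assume that $\|\dv T\|<\infty$, that $u$ is Borel and, after multiplying $T$ and $u$ by a constant, that $\int|u|^q\,dx=|B|$. Let $\psi$ be the potential of Lemma \ref{potential} for $f=|u|^q$.

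Applying Lemma \ref{test} to $\psi_\ep$ gives
\[
 \|\dv T\|\geq\int D^2\psi_\ep:dT=\int T_\ep:dD^2\psi\geq\int_{G_+}T_\ep:A\,dx .
\]
At a point of $G_+$ we have $A\xi=0$. So the arithmetic--geometric mean inequality and \eqref{enclose-ep} imply
\[
 T_\ep:A=\tr\big((T_\ep)_\xi A_\xi\big)\geq n\,d_\xi(T_\ep)\,d_\xi(A)\geq\frac n\rho\,|\xi\cdot\nabla u_\ep|.
\]
Put $w_z(t)=u(c(z)+tz)$ and $w_{z,\ep}(t)=u_\ep(c(z)+tz)$. By \eqref{disint},
\begin{equation}\label{key}
 \|\dv T\|\geq n\int_{\Sn}\int_0^\infty\rho^{n-1}|w_{z,\ep}'|\,dt\,d\sigma(z).
\end{equation}

Since $u_\ep\to u$ in $L^q$, \eqref{disint} provides a sequence $\ep_j\to0$ such that $w_{z,\ep_j}\to w_z$ in $L^q(\rho^ndt)$ for almost every $z$. This implies convergence in $L^1_{\rm loc}(0,\infty)$. Let $m(z)$ be the lower limit of the inner integral in \eqref{key} along this sequence. By Fatou's lemma,
\begin{equation}\label{fatou}
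 \|\dv T\|\geq n\int_{\Sn}m\,d\sigma .
\end{equation}
In particular $m$ is finite almost everywhere. By lower semicontinuity of the weighted total variation, for almost every $z$ we have $w_z\in BV_{\rm loc}(0,\infty)$ and
\begin{equation}\label{raybound}
 m(z)\geq\int_{(0,\infty)}\rho^{n-1}\,d|Dw_z|\geq1,
\end{equation}
where the last step uses \eqref{mass} and Lemma \ref{oneD}. Thus $\|\dv T\|\geq n\omega_n$.
\end{proof}

\section{The case of equality}\label{sec:equal}

In this section we complete the proof of Theorem \ref{main}. Round spheres with constant multiplicity give equality. Conversely, suppose that
\[
 V\geq V_u,\qquad\int|u|^q\,dx=|B|,\qquad\|\delta V\|=n\omega_n .
\]
We keep the notation of the last proof, with $T=T_V$. By \eqref{fatou}, equality holds in \eqref{raybound} almost everywhere. Lemma \ref{oneD} then shows that for all $z$ in a Borel set $Z\subset\Sn$ of full measure,
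\begin{equation}\label{structure}
 \begin{gathered}
 w_z=h(z)\mathbf 1_{(0,r(z))},\qquad|h(z)|\,r(z)^{n-1}=1,\\
 A(c(z)+tz)=\frac{I-z\otimes z}t\quad\text{for all }t>0.
 \end{gathered}
\end{equation}
The functions $h$, $r$ and $c$ can be recovered from integrals over the fibres $L_z$, so they are measurable, and we may take them to be Borel. At this stage the centre $c(z)$ could still depend on $z$. We will exclude this by showing that the level sets of $u$ have no boundary other than the points $p(z)=c(z)+r(z)z$.

For $s\neq0$ put $Z_s=\{z\in Z:h(z)/s>1\}$. By Proposition \ref{rays} and \eqref{structure}, $E_s$ agrees up to a null set with the union of the segments from $c(z)$ to $p(z)$, $z\in Z_s$, and
\begin{equation}\label{volEs}
 (n+1)|E_s|=\int_{Z_s}r^{n+1}\,d\sigma .
\end{equation}

\begin{lem}\label{ends}
If $E_s$ has finite perimeter, then $p(z)\in\partial^*E_s$ for almost every $z\in Z_s$.
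\end{lem}
\begin{proof}
Let $v=\mathbf 1_{E_s}$. Along a sequence $\ep_j\to0$, the restrictions of $v_{\ep_j}$ to $L_z$ converge in $L^1_{\rm loc}$ to $\mathbf 1_{(0,r(z))}$ for almost every $z\in Z_s$. Let $0\leq g\in C_c(\R^{n+1})$. Lower semicontinuity on each ray, Fatou's lemma and \eqref{disint} give
\[
 \int_{Z_s}g(p(z))\,r(z)^n\,d\sigma\leq\liminf_{j\to\infty}\int_{G_+}g\,|\xi\cdot\nabla v_{\ep_j}|\,dx\leq\int_{\partial^*E_s}g\,d\cH^n .
\]
So the image of $r^n\sigma|_{Z_s}$ under $p$ is concentrated on $\partial^*E_s$.
\end{proof}

\begin{lem}\label{perim}
For almost every $s$ we have $P(E_s)=\int_{Z_s}r^n\,d\sigma$.
\end{lem}
\begin{proof}
Suppose that $E_s$ has finite perimeter. Let $\nu$ be its unit normal, and on $\partial^*E_s$ define
\[
 F=\liminf_{j\to\infty}\,(I-\nu\otimes\nu):D^2\psi_{1/j}\geq0 .
\]
Lemma \ref{test}, the inequality $V\geq V_u$, \eqref{levels} and Fatou's lemma imply
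\begin{equation}\label{Ftotal}
 \int_\R\int_{\partial^*E_s}F\,d\cH^n\,ds\leq n\omega_n .
\end{equation}
We bound $F$ from below in two ways, using the identity
\[
 (I-\nu\otimes\nu):(I-z\otimes z)=n-1+(\nu\cdot z)^2 .
\]

First, by \eqref{structure}, at almost every point of $E_s$ we have $A=t^{-1}(I-\xi\otimes\xi)$ with $t<|s|^{-1/(n-1)}$. Since $D^2\psi\geq\mathbf 1_{E_s}A\,dx$ and $\eta_\ep*\mathbf 1_{E_s}\to\frac12$ on $\partial^*E_s$, it follows that
\[
 F\geq a_s:=\tfrac{n-1}2\,|s|^{\frac1{n-1}}>0\quad\text{on }\partial^*E_s .
\]

Second, consider the Borel set $\Sigma_s=p(Z_s)\cap\partial^*E_s$. On it write $\theta=|\nu\cdot\xi|$ and $r=r\circ\xi$. Since $\Sigma_s\subset G$, the expansion \eqref{taylor} gives $D^2\psi_\ep\to A$ there, and so
\[
 F=\frac{n-1+\theta^2}r=\frac{n\theta}r+\frac{(1-\theta)(n-1-\theta)}r\quad\text{on }\Sigma_s .
\]
By Lemma \ref{ends}, $\xi$ maps $\Sigma_s$ bijectively onto almost all of $Z_s$. Its tangential Jacobian is $\theta r^{-n}$, so the area formula gives
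\begin{equation}\label{area}
 \int_{\Sigma_s}\frac\theta r\,d\cH^n=\int_{Z_s}r^{n-1}\,d\sigma,\qquad
 \int_{\Sigma_s}\theta\,d\cH^n=\int_{Z_s}r^n\,d\sigma .
\end{equation}
Combining the two bounds, we obtain
\begin{align*}
 \int_{\partial^*E_s}F\,d\cH^n\geq{}&n\int_{Z_s}r^{n-1}\,d\sigma+\int_{\Sigma_s}\frac{(1-\theta)(n-1-\theta)}r\,d\cH^n\\
 &+a_s\cH^n(\partial^*E_s\setminus\Sigma_s).
\end{align*}
The integral over $s$ of the first term on the right is $n\int|h|r^{n-1}d\sigma=n\omega_n$. By \eqref{Ftotal} the other two terms, which are non-negative, vanish for almost every $s$. For such $s$, the set $\Sigma_s$ is almost all of $\partial^*E_s$, and $\theta=1$ almost everywhere on it. The claim now follows from \eqref{area}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Choose $s$ with $|E_s|>0$ for which Lemma \ref{perim} holds. By H\"older's inequality, \eqref{volEs} and the isoperimetric inequality,
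\[
 P(E_s)=\int_{Z_s}r^n\,d\sigma\leq\sigma(Z_s)^{\frac1{n+1}}\big((n+1)|E_s|\big)^{\frac n{n+1}}\leq\Big(\frac{\sigma(Z_s)}{\omega_n}\Big)^{\frac1{n+1}}P(E_s).
\]
Equality therefore holds throughout. So $Z_s$ has full measure, $r$ is constant, and $E_s$ is a ball of radius $r$. By \eqref{structure}, $h$ is constant and $u=h\mathbf 1_{E_s}$.

It remains to identify $V$. Take the centre of the ball as origin and put $\phi=(|x|^2+\ep^2)^{1/2}$. Then $S:D^2\phi\geq(n-1)/\phi$ for every $S$, and $S:D^2\phi=n/\phi$ when $S=x^\perp$. Lemma \ref{test} gives
\[
 n\omega_n\geq\frac{n\omega_n|h|r^n}{(r^2+\ep^2)^{1/2}}+(n-1)\int\frac{d(V-V_u)}{(|x|^2+\ep^2)^{1/2}} .
\]
Since $|h|r^{n-1}=1$, letting $\ep\to0$ shows that $V=V_u$.
\end{proof}

\section{Convergence of almost minimisers}\label{sec:conv}

Theorem \ref{main} applies to weak limits of boundaries, and this leads to the following stability statement.

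\begin{thm}
Let $E_j\subset\R^{n+1}$, $n\geq2$, be sets of finite perimeter with $|E_j|=|B|$ and $\|\delta V_{E_j}\|\to n\omega_n$. Then, after translations, $|E_j\triangle B|\to0$ and $P(E_j)\to\omega_n$.
\end{thm}
\begin{proof}
It suffices to prove the assertion for a subsequence. Write $V_j=V_{E_j}$, let $|\delta V_j|$ be the total variation measure of its first variation, and let $B_R$ be the open ball of radius $R$ about the origin. Allard's Sobolev inequality \cite[\S7]{All} gives
\begin{equation}\label{MS}
 \Big(\int_{\partial^*E_j}\chi^{\frac n{n-1}}\,d\cH^n\Big)^{\frac{n-1}n}\leq C\int_{\partial^*E_j}|\nabla\chi|\,d\cH^n+C\int\chi\,d|\delta V_j|
\end{equation}
for smooth $\chi\geq0$ of compact support. By cutting off, it also holds when $\chi$ is constant outside a compact set. Taking $\chi=1$ gives a uniform bound $P(E_j)\leq P_0$.

By the relative isoperimetric inequality in unit cubes, we can translate the sets so that a fixed cube contains a definite part of each $E_j$. After passing to a subsequence, $E_j\to E$ in $L^1_{\rm loc}$, with $|E|=\lambda|B|$ and $0<\lambda\leq1$. Integral varifolds with bounded mass and first variation form a compact class \cite[6.4]{All}, so we may also assume that $V_j$ converges to an integral varifold $V$. Its weight dominates $|D\mathbf 1_E|$, and since $V$ is rectifiable this implies $V\geq V_E$.

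To estimate the part which may escape to infinity, take a smooth function $0\leq\chi\leq1$ which vanishes on $B_R$, equals one outside $B_{3R}$, and satisfies $|\nabla\chi|\leq1/R$. By superadditivity of $d_z$, the stress
\[
 \chi\,T_{V_j}+R^{-1}\mathbf 1_{E_j}I\,dx
\]
encloses $\chi\mathbf 1_{E_j}$. Theorem \ref{tensor} then gives
\[
 |\delta V_j|(\R^{n+1}\setminus B_R)+\frac{2P_0}R\geq n\omega_n\Big(\frac{|E_j\setminus B_{3R}|}{|B|}\Big)^{1/q}.
\]
Also $\liminf|\delta V_j|(B_R)\geq|\delta V|(B_R)$. Adding these inequalities and letting $j\to\infty$ and then $R\to\infty$, we find
\[
 n\omega_n\geq\|\delta V\|+n\omega_n(1-\lambda)^{1/q}\geq n\omega_n\big(\lambda^{1/q}+(1-\lambda)^{1/q}\big).
\]
As $q>1$ and $\lambda>0$, this forces $\lambda=1$ and $\|\delta V\|=n\omega_n$. Thus $E_j\to E$ in $L^1$. By Theorem \ref{main}, after a translation $E=B$ and $V=V_B$.

Consequently $|\delta V_j|(\R^{n+1}\setminus B_2)\to0$, and the area of $\partial^*E_j$ in $B_3\setminus B_2$ tends to zero. Apply \eqref{MS} with $\chi=0$ on $B_2$ and $\chi=1$ outside $B_3$. It shows that the area outside $B_3$ tends to zero as well. Hence $P(E_j)\to\omega_n$.
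\end{proof}

\section{Generalizations}\label{sec:gen}

We conclude with two further consequences of Theorem \ref{tensor}, and with the limits of the result.

\subsection{Anisotropic surface stresses}
Serre's inequality \cite{Ser} bounds an integral of a power of $\det T$ in terms of $\|\dv T\|$, and gives no information when $\det T=0$. Theorem \ref{tensor} involves only the $n\times n$ minors of $T$. In particular it applies to tangential stresses with arbitrary anisotropy.

\begin{cor}
Let $E\subset\R^{n+1}$, $n\geq2$, be a bounded smooth domain with second fundamental form $\mathrm{II}$. Let $M$ be a smooth positive definite symmetric tensor on $\partial E$ with $\det M\geq1$. Then
\[
 \int_{\partial E}\sqrt{|\dv_{\partial E}M|^2+(M:\mathrm{II})^2}\,d\cH^n\geq n\omega_n\Big(\frac{|E|}{|B|}\Big)^{\frac{n-1}{n+1}}.
\]
\end{cor}
\begin{proof}
Extend $M$ by zero in the normal direction. The left-hand side is $\|\dv T\|$ for $T=M\,\cH^n|_{\partial E}$. The cofactor matrix of the extension is $(\det M)\,\nu\otimes\nu$, so $d_z(M)\geq|z\cdot\nu|^{2/n}\geq|z\cdot\nu|$. Thus $T$ encloses $\mathbf 1_E$.
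\end{proof}

\subsection{Diffuse interfaces}
Since no density bound is needed, the same constant holds for phase fields of positive width.

\begin{cor}
Let $n\geq2$, $0\leq W\in C^1(\R)$ and $v\in C^2(\R^{n+1})$. Suppose that $\frac12|\nabla v|^2\leq W(v)$, and that $W(v)$ and $u=\int_0^v\sqrt{2W}$ are integrable. Then
\[
 \int|\Delta v-W'(v)|\,|\nabla v|\,dx\geq n\omega_n\Big(\frac1{|B|}\int|u|^q\,dx\Big)^{1/q}.
\]
\end{cor}
\begin{proof}
Let $e=\frac12|\nabla v|^2+W(v)$ and $T=eI-\nabla v\otimes\nabla v$. Then $\dv T=(W'(v)-\Delta v)\nabla v$. The eigenvalue of $T$ in the direction of $\nabla v$ is non-negative by hypothesis, and the other eigenvalues equal $e\geq|\nabla u|$. So $T\,dx\geq T_{V_u}$, and $T\,dx$ encloses $u$ by Lemma \ref{var-enc}.
\end{proof}

\subsection{Necessity of the hypotheses}
The restriction $n\geq2$ cannot be dropped. For $n=1$ the inequality \eqref{sets} would read $\|\delta V_E\|\geq2\pi$, whereas an equilateral triangle has $\|\delta V_E\|=3\sqrt3$.

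The mass of $V$ must be finite. The union of the hyperplanes containing the facets of a cube has zero first variation.

Finally, the volume cannot be replaced by the perimeter in any dimension. Let $E$ be the intersection of two large balls of equal radius whose boundaries meet along the rim of a unit $n$-disc $D$. As the radius tends to infinity, $\|\delta V_E\|\to2n\cH^n(D)$ and $P(E)\to2\cH^n(D)$. Hence
\[
 \frac{(\|\delta V_E\|/n)^n}{P(E)^{n-1}}\longrightarrow2\cH^n(D)<\omega_n ,
\]
while the first inequality in \eqref{classical} would require this ratio to be at least $\omega_n$.

\begin{thebibliography}{99}
\bibitem{AFM} V. Agostiniani, M. Fogagnolo and L. Mazzieri, \emph{Minkowski inequalities via nonlinear potential theory}, Arch. Ration. Mech. Anal. \textbf{244} (2022), 51--85.
\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.
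\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
\bibitem{Bre} S. Brendle, \emph{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. \textbf{34} (2021), 595--603.
\bibitem{BE} S. Brendle and M. Eichmair, \emph{Proof of the Michael--Simon--Sobolev inequality using optimal transport}, J. Reine Angew. Math. \textbf{804} (2023), 1--10.
\bibitem{Cas} P. Castillon, \emph{Submanifolds, isoperimetric inequalities and optimal transportation}, J. Funct. Anal. \textbf{259} (2010), 79--103.
\bibitem{CW} S.-Y. A. Chang and Y. Wang, \emph{Some higher order isoperimetric inequalities via the method of optimal transport}, Int. Math. Res. Not. (2014), no.~24, 6619--6644.
\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{FM} M. Fogagnolo and L. Mazzieri, \emph{A sharp total mean curvature inequality in $\R^3$}, arXiv:2612.06586.
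\bibitem{FS} A. Freire and F. Schwartz, \emph{Mass-capacity inequalities for conformally flat manifolds with boundary}, Comm. Partial Differential Equations \textbf{39} (2014), 98--119.
\bibitem{GM} W. Gangbo and R. J. McCann, \emph{Shape recognition via Wasserstein distance}, Quart. Appl. Math. \textbf{58} (2000), 705--737.
\bibitem{GL} P. Guan and J. Li, \emph{The quermassintegral inequalities for $k$-convex starshaped domains}, Adv. Math. \textbf{221} (2009), 1725--1732.
\bibitem{HK} E. Heintze and H. Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 451--470.
\bibitem{Kla} B. Klartag, \emph{Needle decompositions in Riemannian geometry}, Mem. Amer. Math. Soc. \textbf{249} (2017), no.~1180.
\bibitem{LL} J. Li and X. Li, \emph{Minkowski inequality for surfaces}, arXiv:2612.06212.
\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
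\bibitem{McC} R. J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. \textbf{80} (1995), 309--323.
\bibitem{MeS} U. Menne and C. Scharrer, \emph{An isoperimetric inequality for diffused surfaces}, Kodai Math. J. \textbf{41} (2018), 70--85.
\bibitem{MiS} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.
\bibitem{Qiu} G. Qiu, \emph{A family of higher-order isoperimetric inequalities}, Commun. Contemp. Math. \textbf{17} (2015), 1450015.
\bibitem{San} M. Santilli, \emph{The optimal isoperimetric inequality for varifolds}, arXiv:2609.24716.
\bibitem{Ser} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.
\bibitem{Tru} N. S. Trudinger, \emph{Isoperimetric inequalities for quermassintegrals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{11} (1994), 411--425.
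\bibitem{Tsi} R. Tsiamis, \emph{The sharp isoperimetric inequality for varifolds in codimension two}, arXiv:2609.22447.
\bibitem{Vil} C. Villani, \emph{Optimal transport: old and new}, Springer, 2009.
\end{thebibliography}

\end{document}
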